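\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cH}{H}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
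\newcommand{\bx}{\mathbf{x}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\vare}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[The second Brauer-Thrall conjecture for MCM modules]
{The second Brauer-Thrall conjecture\\ for maximal Cohen-Macaulay modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Countable Cohen-Macaulay type, bounded Cohen-Macaulay type, Cohen-Macaulay approximation, Kodaira-Spencer class, discrepancy}
\subjclass[2020]{Primary 13C14, 16G60; Secondary 13D10, 14B05}

\begin{abstract}
We prove the second Brauer-Thrall conjecture for maximal Cohen-Macaulay modules over every complete Cohen-Macaulay local ring whose residue field is uncountable, algebraically closed and of characteristic zero. We also answer a question of Huneke and Leuschke for uncountable residue fields of characteristic zero: an excellent Cohen-Macaulay isolated singularity of countable Cohen-Macaulay type has finite type.

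In dimension at least three both results follow from a complete list of the rings of countable or bounded type. The list is obtained by computing the Kodaira-Spencer map of the Cohen-Macaulay approximation of a family of arcs. Its vanishing gives a sharp bound for discrepancies on a resolution.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Brauer-Thrall conjectures were carried over from finite dimensional algebras to Cohen-Macaulay singularities by E.\ Dieterich \cite{die} and Y.\ Yoshino \cite{yos}. We use Cohen-Macaulay approximation of flat families to prove the second conjecture over fields such as \(\mathbb{C}\).

A Cohen-Macaulay (CM) local ring \(R\) has \emph{finite}, respectively \emph{countable}, CM type if it has finitely, respectively countably, many indecomposable maximal Cohen-Macaulay (MCM) modules up to isomorphism. It has \emph{bounded} CM type if the multiplicities of these modules are bounded. It has \emph{strongly unbounded} CM type if for infinitely many \(n\) there are infinitely many indecomposable MCM modules of multiplicity \(n\). The second Brauer-Thrall conjecture, in the form given by G.\ Leuschke and R.\ Wiegand \cite[Section 1]{lw:bt}, says that for an infinite residue field
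\begin{equation}\label{eq.BT}
\text{unbounded CM type}\quad\Longrightarrow\quad\text{strongly unbounded CM type.}
\end{equation}
A closely related question was asked by C.\ Huneke and Leuschke \cite[Section 2]{hl}: must a complete isolated singularity of countable CM type have finite CM type?

Both problems are solved in dimension one, by R.\ Karr and Wiegand \cite{kw} and by Leuschke and Wiegand \cite[17.10]{lw:book}. For isolated hypersurface singularities \eqref{eq.BT} is due to Dieterich \cite{die} and to D.\ Popescu and M.\ Roczen \cite{pr}. The hypersurfaces of countable type and of bounded type are classified in \cite{bgs,kno} and \cite{lw:hyp}. The induction step of S.\ O.\ Smal{\o} \cite{sma}, which produces many infinite families from one, is known for isolated singularities and has been applied to particular rings; see \cite[Section 5]{lw:bt}.

More is known for graded modules over standard graded rings. D.\ Eisenbud and J.\ Herzog classified the rings of graded finite type \cite{ehe}, and B.\ Stone answered the graded form of the question of Huneke and Leuschke for non-Gorenstein rings \cite{sto}. D.\ Faenzi and J.\ Pons-Llopis determined the graded representation type of all reduced rings of dimension at least two \cite{fp}. In these works families of MCM modules arise as syzygies of modules of small dimension, and degrees are used to tell the syzygies apart. For a local ring a substitute for the degree argument has been missing.

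Our starting point is R.\ Ile's work \cite{ile}. He shows that the MCM approximation \(0\ra L\ra M\ra N\ra 0\) of M.\ Auslander and R.-O.\ Buchweitz \cite{ab} can be formed in flat families and commutes with Kodaira-Spencer maps. If \(\Hom(L,N)=0\), a family of modules \(N\) which varies therefore has approximations which vary \cite[5.1, 12.5 and 12.7]{ile}. We apply this idea to syzygies of arcs which are transversal to an exceptional divisor \(D\) on a resolution. Here \(\Hom(L,N)\) is far from zero. However, the motions of the arc which it accounts for are given by an explicit Jacobian formula, and their order along \(D\) can be estimated. Either the approximations vary with the arc, or \(D\) satisfies a strong discrepancy inequality; see Theorem \ref{thm.disc}. These inequalities determine the tangent cone unless \(R\) is a hypersurface; see Theorem \ref{thm.cone}.

Let \(k\) be an uncountable algebraically closed field of characteristic zero and let \(R\) be a complete CM local ring with residue field \(k\). Theorem \ref{thm.list} says that countable and bounded CM type are equivalent if \(\dim R\geq 3\). They hold exactly for the regular rings, the hypersurfaces \(A_{n}\), \(D_{n}\), \(E_{6}\), \(E_{7}\), \(E_{8}\), \(A_{\infty}\), \(D_{\infty}\), and the two rings
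\begin{equation}\label{eq.AR}
k[[x^{2},xy,xz,y^{2},yz,z^{2}]]\quad\text{and}\quad
k[[x_{0},\dots,x_{4}]]\big/I_{2}\begin{pmatrix}x_{0}&x_{1}&x_{3}\\ x_{1}&x_{2}&x_{4}\end{pmatrix}
\end{equation}
of Auslander and I.\ Reiten \cite{ar}. Every other ring of dimension at least three has uncountably many indecomposable MCM modules in each of infinitely many multiplicities. There is no condition on the singular locus, and for this reason we extend Smal{\o}'s step to non-isolated singularities in Proposition \ref{prop.smalo}.

Surfaces need a separate argument, given in Section \ref{sec.surf}. We then obtain \eqref{eq.BT} for \(R\) of any dimension in Theorem \ref{thm.BT}. The question of Huneke and Leuschke is answered positively in Theorem \ref{thm.HL}, for all excellent rings with uncountable residue field of characteristic zero. Countable residue fields and positive characteristic are not treated.

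\section{Preliminaries}
The field \(k\) is uncountable, algebraically closed and of characteristic zero. Except in Theorem \ref{thm.HL}, \((R,\m)\) is a complete CM local \(k\)-algebra with residue field \(k\), dimension \(d\) and canonical module \(\omega\). Modules are finite, and `countable' includes finite. The number of generators and the multiplicity of an MCM module satisfy \(\mu(M)\leq e(M)\leq e(R)\mu(M)\). We write \(\Syz_{i}N\) for the \(i\)th syzygy in the minimal free resolution of \(N\).

\subsection{Truncations}
For \(R\)-modules \(M\) and \(N\) there is a number \(c\) such that every map \(M/\m^{j+c}M\ra N/\m^{j+c}N\) agrees modulo \(\m^{j}\) with a map \(M\ra N\). This result of R.\ Guralnick has the following consequences; see \cite{gur} and \cite[Chapter 1]{lw:book}.
\begin{enumerate}
\item[(G1)] If \(M/\m^{j}M\) is isomorphic to (a direct summand of) \(N/\m^{j}N\) for all \(j\), then \(M\) is isomorphic to (a direct summand of) \(N\).
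\item[(G2)] If \(M\) is indecomposable, so is \(M/\m^{j}M\) for \(j\gg 0\).
\end{enumerate}
For (G2), note that an endomorphism of \(M\) is invertible or is nilpotent modulo \(\m\).

\begin{defn}
The ring \(R\) satisfies (TC) if for each \(j\) the truncations \(M/\m^{j}M\) of the MCM modules \(M\) form countably many isomorphism classes.
\end{defn}
Countable CM type implies (TC). For an isolated singularity the converse holds. Indeed there is then a system of parameters \(\bx\) such that \(M/\bx M\) determines the MCM module \(M\); see \cite{yos} and \cite[Section 4]{lw:bt}.

\begin{lem}\label{lem.summand}
If \(\bx\) is a system of parameters, \(M\) is MCM and \(Y=M/\bx M\), then \(Y\) is a direct summand of \(\Syz_{d}Y/\bx\Syz_{d}Y\).
\end{lem}
\begin{proof}
By \cite[11.3]{ile}, which refines \cite[3.6]{ads}, this holds for any \(R/(\bx)\)-module which lifts to \(R/(\bx)^{2}\). The module \(M/(\bx)^{2}M\) is a lifting of \(Y\).
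\end{proof}

The next lemma is a variant of \cite[1.3]{hl} and uses the same kind of modules.
\begin{lem}\label{lem.sing}
If \(R\) satisfies \textup{(TC)}, its singular locus has dimension at most one.
\end{lem}
\begin{proof}
Suppose \(R_{\mathfrak{q}}\) is singular and \(x,y\) is part of a system of parameters for \(R/\mathfrak{q}\). For \(\lambda\in k\) choose a minimal prime \(\p_{\lambda}\) of \(\mathfrak{q}+(x-\lambda y)\). It does not contain \(y\). Put \(M_{\lambda}=\Syz_{d}(R/\p_{\lambda})\). Multiplication by \(x-\lambda y\) on \(M_{\lambda}\) factors through a free module. Multiplication by \(y\) does not, since \(M_{\lambda}\) is not free at \(\p_{\lambda}\).

Apply Guralnick's result to maps from \(M_{\lambda}\) to its free cover. Together with the Artin-Rees lemma and Krull's intersection theorem it gives a \(j\) such that multiplication by \(y\) on \(M_{\lambda}/\m^{j}M_{\lambda}\) does not factor through a free \(R/\m^{j}\)-module. Uncountably many \(\lambda\) share the same \(j\). By (TC) two of them, \(\lambda\neq\lambda'\), have isomorphic truncations. On this truncation both \(x-\lambda y\) and \(x-\lambda'y\) factor through free modules. Hence so does \(y\), a contradiction.
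\end{proof}

\subsection{Flat families}
Let \(A\) be a smooth finite type \(k\)-domain. The ring \(R_{A}=\varprojlim (R/\m^{j})\ot_{k}A\) is noetherian and its maximal ideals lie over \(k\)-points of \(\Spec A\). A \emph{family} is an \(A\)-flat finite \(R_{A}\)-module \(\mc{N}\). Its fibres \(\mc{N}_{p}\) at the \(k\)-points \(p\) are \(R\)-modules. If \(M\) is MCM then \(M_{A}=M\ot_{R}R_{A}\) is a family, being free over \(A[[\bx]]\) for a system of parameters \(\bx\).

A tangent vector \(w\colon A\ra k[\vare]\) at \(p\), where \(\vare^{2}=0\), gives an extension \(\mc{N}\ot_{A}k[\vare]\) of \(\mc{N}_{p}\) by itself. Its class is the \emph{Kodaira-Spencer class} \(\kappa_{w}(\mc{N})\in\Ext^{1}_{R}(\mc{N}_{p},\mc{N}_{p})\). A property holds for \emph{very general} \(p\) if it holds outside a countable union of proper closed subsets. Such points are dense since \(k\) is uncountable.

\begin{lem}\label{lem.const}
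Assume \textup{(TC)} and let \(\mc{M}\) be a family with MCM fibres. Then the very general fibres are isomorphic to each other, and \(\kappa_{w}(\mc{M})=0\) for all tangent vectors \(w\) at a very general point.
\end{lem}
\begin{proof}
Fix \(j\). Over a dense open set \(\mc{M}/\m^{j}\mc{M}\) is \(A\)-free, say of rank \(r\). It defines a morphism from this set to the scheme of \(R/\m^{j}\)-module structures on \(k^{r}\). The image meets countably many \(\mathrm{GL}_{r}\)-orbits, so a dense open set \(U_{j}\) maps into one orbit. The map from \(\mathrm{GL}_{r}\) to the orbit is smooth, so every \(k[\vare]\)-point of the orbit lifts to \(\mathrm{GL}_{r}\). Hence for \(p\in U_{j}\) the \(R\)-modules \(\mc{M}\ot_{A}k[\vare]\) and \(\mc{M}_{p}^{\oplus2}\) are isomorphic modulo \(\m^{j}\).

By (G1) the fibres at the points \(p\) of \(\bigcap U_{j}\) are isomorphic, and \(\mc{M}\ot_{A}k[\vare]\cong\mc{M}_{p}^{\oplus 2}\). An extension whose middle term is isomorphic to the sum of its end terms splits \cite{miy}.
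\end{proof}

The following is the form of \cite[5.1 and 12.5]{ile} which we need. We include the proof since \(R_{A}\) is not of finite type over \(A\).
\begin{lem}\label{lem.approx}
Assume \textup{(TC)} and let \(\mc{N}\) be a family whose fibres have depth at least \(d-1\). For every tangent vector \(w\) at a very general point \(p\) one has
\begin{equation*}
\kappa_{w}(\mc{N})=\sum_{i}s_{i}\eta_{i}\quad\text{for some}\quad\eta_{i}\in\Ext^{1}_{R}(\mc{N}_{p},\omega)\ \text{and}\ s_{i}\in\Hom_{R}(\omega,\mc{N}_{p}).
\end{equation*}
\end{lem}
\begin{proof}
We have \(\Ext^{i}_{R}(\mc{N}_{p},\omega)=0\) for all \(p\) and all \(i\geq 2\). By cohomology and base change \cite[2.9]{ile}, the vanishing for \(i=2\) implies that \(\Ext^{1}_{R_{A}}(\mc{N},\omega_{A})\) has fibres \(\Ext^{1}_{R}(\mc{N}_{p},\omega)\). Generators of this module define an extension of families
\begin{equation*}
0\ra\omega_{A}^{\oplus r}\lra\mc{M}\xrightarrow{\ \pi\ }\mc{N}\ra 0
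\end{equation*}
with \(\Ext^{i}_{R}(\mc{M}_{p},\omega)=0\) for all \(i>0\). So the fibres of \(\mc{M}\) are MCM. Since \(\pi\ot k[\vare]\) is a map of extensions, \(\pi_{p}^{*}\kappa_{w}(\mc{N})=(\pi_{p})_{*}\kappa_{w}(\mc{M})\), which is zero by Lemma \ref{lem.const}. Hence \(\kappa_{w}(\mc{N})\) is in the image of the connecting map \(\Hom_{R}(\omega^{\oplus r},\mc{N}_{p})\ra\Ext^{1}_{R}(\mc{N}_{p},\mc{N}_{p})\).
\end{proof}

\section{Uncountable families of large multiplicity}
Smal{\o}'s argument \cite{sma} needs almost split maps, and the category of MCM modules over a non-isolated singularity lacks some of them. We show that Cohen-Macaulay approximation supplies them for the category of truncations.

\begin{prop}\label{prop.smalo}
If \(R\) does not satisfy \textup{(TC)}, then for infinitely many \(n\) there are uncountably many indecomposable MCM modules of multiplicity \(n\).
\end{prop}
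\begin{proof}
For a system of parameters \(\bx\) put \(\varLambda=R/(\bx)\). Let \(\mathsf{Y}\) be the category of direct summands of the modules \(M/\bx M\) with \(M\) MCM. By assumption we can choose \(\bx\) such that \(\mathsf{Y}\) has uncountably many indecomposable objects.

Let \(N\) be a \(\varLambda\)-module and \(M_{N}\ra N\) its MCM approximation over \(R\). Every map from an MCM module to \(N\) factors through \(M_{N}\) \cite{ab}. Hence \(M_{N}/\bx M_{N}\ra N\) is a right \(\mathsf{Y}\)-approximation. If \(Y\) is indecomposable in \(\mathsf{Y}\), compose a right almost split map \(N\ra Y\) of \(\varLambda\)-modules with this approximation. The result is right almost split in \(\mathsf{Y}\). The duality \(\Hom_{\varLambda}(-,\omega/\bx\omega)\) takes \(M/\bx M\) to \(\Hom_{R}(M,\omega)\ot\varLambda\) and so preserves \(\mathsf{Y}\). Hence \(\mathsf{Y}\) has left almost split maps too. It follows that the graph of irreducible maps in \(\mathsf{Y}\) is locally finite. Its connected components are countable, so there are uncountably many of them.

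Fix \(b\) and suppose that a component does not contain \(\varLambda\) and consists of modules of length at most \(b\). Take \(Y_{0}\) in it and a non-zero map \(\varLambda\ra Y_{0}\). Repeated factorisation through minimal right almost split maps gives arbitrarily long chains \(Y_{r}\ra\dots\ra Y_{0}\) of irreducible maps in the component with non-zero composition. This contradicts the Harada-Sai lemma, which gives \(r<2^{b}\).

Thus \(\mathsf{Y}\) has uncountably many indecomposables of length greater than \(b\). Each is a summand of \(M/\bx M\) for an indecomposable MCM module \(M\), and then \(e(M)\geq\mu(M)>b/\operatorname{length}\varLambda\). Each \(M\) accounts for finitely many of them. So uncountably many such \(M\) have the same multiplicity. Since \(b\) is arbitrary, we are done.
\end{proof}

\section{The Kodaira-Spencer map of a family of arcs}\label{sec.arc}
We turn Lemma \ref{lem.approx} into an inequality for divisors on a resolution. In this section and the next, \(d\geq 3\) and \(R\) satisfies (TC). By Lemma \ref{lem.sing} and Serre's criterion \(R\) is a normal domain.

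Let \(U\) be the regular locus of the punctured spectrum of \(R\) and put
\begin{equation*}
\fb=\Hom_{R}(\omega,\m).
\end{equation*}
This module restricts to \(\omega^{-1}\) on \(U\). By Hironaka's theorem there is a projective morphism \(f\colon W\ra\Spec R\), an isomorphism over \(U\), such that \(W\) is regular, \(W\setminus U\) is a simple normal crossing divisor, and \(\m\) and \(\fb\) generate invertible sheaves \(G\) and \(H\) on \(W\). The sheaf \(\omega_{W}=f^{!}\omega\) is invertible and equals \(\omega\) on \(U\). We write
\begin{equation*}
G=\OO_{W}(-Z),\quad Z=\sum v_{D}D\qquad\text{and}\qquad H=\omega_{W}^{-1}(E),\quad E=\sum a_{D}D
\end{equation*}
with \(E\) supported on \(W\setminus U\). The sheaves \(G\) and \(H\) are globally generated. The components of \(Z\) are smooth projective \(k\)-varieties of dimension \(n=d-1\).

\begin{thm}\label{thm.disc}
Every component \(D\) of \(Z\) satisfies \(a_{D}\geq(d-3)v_{D}\). If equality holds, then \(H^{2}\cdot G^{d-3}\cdot D>0\).
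\end{thm}

Fix \(D\) and put \(a=a_{D}\) and \(v=v_{D}\). We first construct the arcs. Choose an affine open set \(\Spec B\) in \(W\) which meets \(D\) and no other component of \(W\setminus U\). After shrinking it, \(D\) has an equation \(z\), and \(G\) and \(H\) are generated by elements \(t_{0}\in\m\) and \(\theta_{0}\in\fb\). Since \(B/(z)\) is smooth over \(k\), the \(z\)-adic completion of \(B\) is \((B/(z))[[z]]\). Let \(A\) be a domain, {\'e}tale over \(B/(z)\), in which the unit \(t_{0}/z^{v}\) has a \(v\)th root. Rescaling \(z\) by this root gives homomorphisms
\begin{equation*}
R\lra B\lra A[[z]]\quad\text{with}\quad t_{0}\equiv z^{v}\bmod z^{v+1}.
\end{equation*}
Then \(\mc{C}=A[[z]]\) is a family, generated over \(R_{A}\) by \(1,z,\dots,z^{v-1}\).

Let \(p\) be a \(k\)-point of \(\Spec A\) with local coordinates \(y_{1},\dots,y_{n}\). We also write \(p\) for its image in \(D\). The completion of \(\OO_{W,p}\) is \(O=k[[y,z]]\) and the fibre of \(\mc{C}\) is \(C=O/(y)=k[[z]]\). Let \(\sigma\) be the generator of \(\omega_{W}\ot O\) with \(\theta_{0}(\sigma)=z^{-a}\). Then
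\begin{equation}\label{eq.order}
t\in z^{v}O\ \text{ for }t\in\m\qquad\text{and}\qquad\theta(\sigma)\in z^{-a}O\ \text{ for }\theta\in\fb.
\end{equation}
Put \(K=k((z))\) and \(Q=K[[y]]\). Let \(\Omega^{*}\) be the exterior algebra over \(Q\) on \(\dd y_{1},\dots,\dd y_{n}\), with the \(K\)-linear exterior derivative \(\dd\). The image of a form \(\psi\) in \(\bar{\Omega}^{*}=\Omega^{*}/(y)\Omega^{*}\) is denoted \(\psi|_{0}\).

\begin{lem}\label{lem.jac}
Let \(p\) be very general. Then every \((n-1)\)-form with coefficients in \(k\) is a \(k[[z]]\)-linear combination in \(\bar{\Omega}^{n-1}\) of forms
\begin{equation}\label{eq.jac}
\dd(\theta(\sigma))\wedge\dd t_{1}\wedge\dots\wedge\dd t_{d-3}\,|_{0}\quad\text{with}\quad\theta\in\fb\ \text{and}\ t_{i}\in\m.
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1.} Let \((F_{*},\partial)\) be the minimal \(R\)-free resolution of \(C\). Put \(N=\Syz_{n-1}C\), a submodule of \(\m F_{n-2}\), and let \(\delta\in\Ext^{n-1}_{R}(C,N)\) be the class of \(F_{n-1}\ra N\). An \((n-1)\)st syzygy \(\mc{N}\) of \(\mc{C}\) over \(R_{A}\) is a family whose fibres have depth at least \(d-1\), and \(\mc{N}_{p}\) is the direct sum of \(N\) and a free module. The Kodaira-Spencer classes of the end terms of a short exact sequence of families commute, up to sign, with the extension class of the fibre. Apply this to the sequences which define \(\mc{N}\), use Lemma \ref{lem.approx}, and project to \(N\). For every tangent vector \(w\) at \(p\) we get a relation of Yoneda products
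\begin{equation}\label{eq.main}
\delta\,\kappa_{w}(\mc{C})=\sum_{i}s_{i}\eta_{i}\quad\text{in}\ \Ext^{n}_{R}(C,N),
\end{equation}
now with \(\eta_{i}\in\Ext^{n}_{R}(C,\omega)\) and \(s_{i}\in\Hom_{R}(\omega,N)\). We will evaluate it at the generic point of the arc.

\emph{Step 2.} The map \(\OO_{W,p}\ra C\) is finite and its image contains a uniformiser, so it is surjective. Thus \(\Spec C\), which is finite over \(R\), is a closed subscheme of \(W\). Its generic point \(\p\) lies in \(U\). It follows that \(Q\) is the completion of \(R_{\p}\). In particular \(R\ra Q\) is flat, \(C\ot_{R}Q=K\) and \(\omega\ot_{R}Q=Q\sigma\).

Let \(\partial\) also denote contraction with \(\sum y_{l}\,\partial/\partial y_{l}\) on \(\Omega^{*}\). Then \((\Omega^{*},\partial)\) is the Koszul resolution of \(K\). Put \(\dd y=\dd y_{1}\wedge\dots\wedge\dd y_{n}\). Grothendieck duality for \(f\) gives
\begin{equation*}
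\Ext^{n}_{R}(C,\omega)\cong\Ext^{n}_{W}(C,\omega_{W})\cong\Ext^{n}_{O}(C,O\sigma),
\end{equation*}
compatibly with localisation at \(\p\). The last group is computed by the Koszul complex over \(O\). Hence \(\eta_{i}\ot Q\) is represented by the cocycle \(\dd y\mapsto c_{i}\sigma\) for some \(c_{i}\) \emph{in} \(k[[z]]\).

\emph{Step 3.} We construct a comparison map \(\alpha\colon F_{*}\ot Q\ra\Omega^{*}\). Give \(y_{l}\) and \(\dd y_{l}\) weight one. Let \(h\) be \(\dd/r\) on forms of weight \(r>0\) and zero on \(K\). By Cartan's formula \(\partial h+h\partial\) is the identity in positive weights. Moreover
\begin{equation}\label{eq.h}
\dd h=0\qquad\text{and}\qquad h\psi|_{0}=\tfrac{1}{i+1}\,\dd\psi|_{0}\quad\text{for }\psi\in\Omega^{i}.
\end{equation}
Fix bases of the \(F_{i}\) such that the basis of \(F_{0}\) maps to \(1,z,\dots,z^{v-1}\) in \(C\). Let \(\alpha_{0}\) take this basis to the same elements of \(K\). For a basis element \(e\) of \(F_{i}\) put \(\alpha_{i}(e)=h\alpha_{i-1}(\partial e)\), and extend \(Q\)-linearly. This is a chain map and \(\dd\alpha_{i}(e)=0\) for all basis elements \(e\). If \(\partial e=\sum t_{e'}e'\), then \(t_{e'}\in\m\) and \eqref{eq.h} gives
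\begin{equation*}
\alpha_{i}(e)|_{0}=\tfrac{1}{i}\sum\dd t_{e'}\wedge\alpha_{i-1}(e')\,|_{0}.
\end{equation*}
By induction \(\alpha_{i}(e)|_{0}\) is a \(k[[z]]\)-linear combination of forms \(\dd t_{1}\wedge\dots\wedge\dd t_{i}|_{0}\) with \(t_{j}\in\m\).

\emph{Step 4.} For \(x\in N\ot Q\) write \(\alpha_{n-2}(x)=\partial\psi\) and put \(\gamma(x)=\psi|_{0}\). The form \(\psi\) is unique modulo \(\partial\Omega^{n}\subseteq(y)\Omega^{n-1}\). So \(\gamma\colon N\ot Q\ra\bar{\Omega}^{n-1}\) is well defined and \(Q\)-linear. Tensor \eqref{eq.main} with \(Q\) and apply \(\gamma\). This gives an equation in \(\Ext^{n}_{Q}(K,\bar{\Omega}^{n-1})\), which we identify with \(\bar{\Omega}^{n-1}\) by evaluating cocycles on \(\dd y\).

Since \(\gamma(\partial e)=\alpha_{n-1}(e)|_{0}\) for \(e\in F_{n-1}\), the class \(\gamma\delta\) is represented by the projection \(\Omega^{n-1}\ra\bar{\Omega}^{n-1}\). The class \(\kappa_{w}(\mc{C})\ot Q\) is the extension \(K[\vare]\) on which \(y_{l}\) acts as \(w(y_{l})\). Up to sign it lifts to contraction \(\iota_{w}\) with \(w\) on the Koszul complex. With Step 2 the equation becomes
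\begin{equation*}
\pm\,\iota_{w}(\dd y)=\sum_{i}c_{i}\,\gamma(s_{i}(\sigma)).
\end{equation*}
The coordinates \(\theta_{e}\) of a map \(s\colon\omega\ra N\subseteq\m F_{n-2}\) belong to \(\fb\). Taking \(\psi=h\alpha_{n-2}(s(\sigma))\) in the definition of \(\gamma\), we find
\begin{equation*}
\gamma(s(\sigma))=\tfrac{1}{n-1}\sum_{e}\dd(\theta_{e}(\sigma))\wedge\alpha_{n-2}(e)\,|_{0}.
\end{equation*}
By Step 3 this is a \(k[[z]]\)-linear combination of the forms \eqref{eq.jac}, as \(n-2=d-3\). Every \((n-1)\)-form with coefficients in \(k\) equals \(\iota_{w}(\dd y)\) for some \(w\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.disc}]
By \eqref{eq.order} the coefficients of the forms \eqref{eq.jac} belong to \(z^{(d-3)v-a}k[[z]]\). Lemma \ref{lem.jac} therefore gives \(a\geq(d-3)v\).

Assume equality. Let \(\bar{\theta}\) and \(\bar{t}\) in \(k[[y]]\) be the residues modulo \(z\) of \(z^{a}\theta(\sigma)\) and \(z^{-v}t\). They are local expressions for the sections \(\theta\) of \(H|_{D}\) and \(t\) of \(G|_{D}\), and \(\bar{\theta}_{0}=\bar{t}_{0}=1\). By Lemma \ref{lem.jac} the values at \(p\) of the forms \(\dd\bar{\theta}\wedge\dd\bar{t}_{1}\wedge\dots\wedge\dd\bar{t}_{d-3}\) span \(\bigwedge^{n-1}T_{p}^{*}D\). In particular some \(\dd\bar{\theta}'\) is non-zero at \(p\), and its product with one of these forms is non-zero at \(p\). After subtracting scalar multiples of \(\theta_{0}\) and \(t_{0}\), we have two sections of \(H|_{D}\) and \(d-3\) sections of \(G|_{D}\) with an isolated common zero at \(p\). Since \(H\) and \(G\) are globally generated, the intersection number is positive \cite[12.2]{ful}.
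\end{proof}

\begin{rem}
The forms \(\alpha_{i}(e)|_{0}\) are products of the differentials of the matrices in \(F_{*}\), as in the description of powers of the Atiyah class by B.\ Ang{\'e}niol and M.\ Lejeune-Jalabert \cite{alj}. The principle that small discrepancy restricts the motion of arcs also underlies the work of T.\ de Fernex and R.\ Docampo on the Nash problem \cite{dfd}.
\end{rem}

\section{The tangent cone}
We combine Theorem \ref{thm.disc} with adjunction on a general surface section. Let \(\varGamma\) be the second Veronese subring of \(k[x,y,z]\) and let \(\varSigma=k[x_{ij}]/I_{2}(x_{ij})\) for a generic \(2\times3\) matrix. Put \(\ell=x_{21}-x_{12}\). Then \(\varGamma\), \(\varSigma\) and \(\varSigma/(\ell)\) are the homogeneous coordinate rings of the Veronese surface, of \(\PP^{1}\times\PP^{2}\) and of the smooth cubic surface scroll. The completions \(\hat{\varGamma}\) and \(\hat{\varSigma}/(\ell)\) are the rings \eqref{eq.AR}.

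\begin{thm}\label{thm.cone}
Suppose \(d\geq3\) and \(R\) satisfies \textup{(TC)}. Then \(R\) is regular or a hypersurface, or else \(\gr_{\m}R\) is a polynomial ring, possibly in no variables, over \(\varGamma\), \(\varSigma\) or \(\varSigma/(\ell)\).
\end{thm}

Keep the notation of Section \ref{sec.arc}. Let \(t_{1},\dots,t_{d-1}\) be general \(k\)-linear combinations of generators of \(\m\), and \(\theta\) a general combination of generators of \(\fb\). As sections of \(G\) and \(H\) they have divisors \(G_{1},\dots,G_{d-1}\) and \(H_{1}\). All closed points of \(W\) lie on \(Z\). Bertini's theorem on the strata contained in \(Z\) shows that these divisors together with \(W\setminus U\) have simple normal crossings. Put
\begin{equation*}
S=\Spec R/(t_{1},\dots,t_{d-2})\qquad\text{and}\qquad\tilde{S}=G_{1}\cap\dots\cap G_{d-2}.
\end{equation*}
Then \(S\) is a CM surface. By Lemma \ref{lem.sing} its punctured spectrum lies in \(U\), and so it equals \(\tilde{S}\setminus Z\). Hence \(S\) is normal and \(\tilde{S}\ra S\) is a resolution. A component of \(W\setminus U\) which is not in \(Z\) can meet \(\tilde{S}\) only inside \(Z\), so by transversality it misses \(\tilde{S}\).

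\begin{lem}\label{lem.rat}
The surface \(S\) has a rational singularity.
\end{lem}
\begin{proof}
Let \(\tau\in\omega\). Since \(\theta'(\tau)\in\m\) for all \(\theta'\in\fb\), the order of \(\tau\) along a component \(D\) of \(Z\) is at least \(a_{D}+v_{D}\). This is at least \((d-2)v_{D}\) by Theorem \ref{thm.disc}. So \(\tau\) restricts to a section of \(\omega_{W}(-(d-2)Z)|_{\tilde{S}}=\omega_{\tilde{S}}\). As \(\omega\) surjects onto \(\omega_{S}\), we get \(\cH^{0}(\omega_{\tilde{S}})=\omega_{S}\). By duality this means \(\cH^{1}(\OO_{\tilde{S}})=0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cone}]
Let \(e\) be the multiplicity of \(S\) and \(Z_{S}=Z|_{\tilde{S}}\). By M.\ Artin's results \cite{art}, \(S\) has embedding dimension \(e+1\), \(Z_{S}^{2}=-e\) and \(Z_{S}\cdot(Z_{S}+K_{\tilde{S}})=-2\). So \(R\) has embedding codimension \(e-1\), and we may assume \(e\geq3\). Since \(e(R)\leq e\), the ring \(R\) has minimal multiplicity \(e\). Hence \(\mu(\omega)=e-1\), and \(\gr_{\m}R\) is CM by \cite{sal}.

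\emph{Step 1.} For a component \(D\) of \(Z\) define
\begin{equation*}
b_{D}=a_{D}-(d-3)v_{D},\quad g_{D}=G^{d-1}\cdot D,\quad h_{D}=H\cdot G^{d-2}\cdot D,\quad q_{D}=H^{2}\cdot G^{d-3}\cdot D.
\end{equation*}
These integers are non-negative, and \(e=\sum v_{D}g_{D}\). By adjunction \(K_{\tilde{S}}+Z_{S}\) is the restriction of \(\sum b_{D}D-H\). Intersecting with \(Z_{S}\) gives
\begin{equation}\label{eq.two}
\sum v_{D}h_{D}+\sum b_{D}g_{D}=2.
\end{equation}
The map \(\theta\) identifies \(\omega_{S}\) with a proper ideal \(J\) of \(\OO_{S}\). The ring \(\OO_{S}/J\) is CM of dimension one and generically reduced, with normalisation \(H_{1}\cap\tilde{S}\). Its multiplicity is therefore \(H\cdot Z_{S}=\sum v_{D}h_{D}\). If the multiplicity were one, \(\OO_{S}/J\) would be regular and \(\mu(J)\geq e\), whereas \(\mu(\omega_{S})=e-1\). So the first sum in \eqref{eq.two} equals two and the second is zero.

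If \(g_{D}>0\) it follows that \(b_{D}=0\), and \(q_{D}\geq1\) by Theorem \ref{thm.disc}. The Hodge inequality for nef classes \cite[1.6.A]{laz} gives \(g_{D}q_{D}\leq h_{D}^{2}\). Hence
\begin{equation*}
3\leq e\leq\sum v_{D}h_{D}^{2}\qquad\text{and}\qquad\sum v_{D}h_{D}=2.
\end{equation*}
So exactly one component \(D\) has \(h_{D}>0\), and it satisfies
\begin{equation}\label{eq.num}
v_{D}=1,\qquad h_{D}=2,\qquad g_{D}=e\in\{3,4\},\qquad q_{D}=1.
\end{equation}

\emph{Step 2.} The scheme \(Y=\Proj\gr_{\m}R\subset\PP^{e+d-2}\) is CM of dimension \(d-1\) and degree \(e\). The sections \(\m\) of \(G\) define a generically finite map \(\phi\colon D\ra Y\). We claim that \(Y\) is integral and \(\phi\) is birational.

The curve \(C=\tilde{S}\cap G_{d-1}\) is affine and meets \(D\) in \(e\) distinct points. The divisor of the function \(t_{d-1}\) on \(\tilde{S}\) is \(Z_{S}+C\), so there is an exact sequence \(0\ra\OO_{\tilde{S}}\ra G|_{\tilde{S}}\ra G|_{C}\ra0\). The sections of \(G|_{\tilde{S}}\) form the maximal ideal of \(S\). By Lemma \ref{lem.rat}, \(\m\ra\cH^{0}(G|_{C})\) is therefore surjective, and \(\phi\) separates the \(e\) points. Thus \(\phi(D)\) has degree at least \(e\). Since \(Y\) is unmixed of degree \(e=g_{D}\), the claim follows.

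\emph{Step 3.} The smooth irreducible surface \(D'=D\cap G_{1}\cap\dots\cap G_{d-3}\) maps birationally onto a general linear section \(Y'\subset\PP^{e+1}\) of \(Y\). On \(D'\) we have \(H^{2}=1\) and \(H\cdot G=2\) by \eqref{eq.num}. Three general sections of \(H\) define a birational morphism \(D'\ra\PP^{2}\), which takes the members of \(|G|\) to conics. Hence \(Y'\) is the birational image of \(\PP^{2}\) by a linear system of conics of dimension \(e+1\). If \(e=4\), it is the Veronese surface. If \(e=3\), it is the projection of the Veronese surface from one of its points, which is the smooth cubic scroll.

By the theorem of Del Pezzo and Bertini \cite{eha}, a variety of minimal degree \(e\geq3\) is a rational normal scroll or a cone over the Veronese surface, where the vertex may be empty. The general sections of a scroll are scrolls. So for \(e=4\), \(Y\) is a cone over the Veronese surface. For \(e=3\) it is a cone over a scroll of type \((1,2)\) or \((1,1,1)\), since type \((3)\) would make \(Y'\) singular. As \(\gr_{\m}R\) is CM, it is the homogeneous coordinate ring of \(Y\).
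\end{proof}

\section{Countable and bounded type in dimension at least three}
We examine the rings left by Theorem \ref{thm.cone}. For hypersurfaces the ideals used by Buchweitz, G.-M.\ Greuel and F.-O.\ Schreyer \cite{bgs} also test (TC).

\begin{lem}\label{lem.hyp}
A singular hypersurface which satisfies \textup{(TC)} is of type \(A_{n}\), \(D_{n}\), \(E_{6}\), \(E_{7}\), \(E_{8}\), \(A_{\infty}\) or \(D_{\infty}\).
\end{lem}
\begin{proof}
Write the equation as \(f=\sum u_{i}^{2}+g(x_{1},\dots,x_{s})\) with \(g\in(x)^{3}\). Let \(I=(a_{1},\dots,a_{r})\) be a proper ideal with \(f\in I^{2}\), say \(f=\sum a_{i}b_{i}\) with \(b_{i}\in I\). On the exterior algebra of a free module of rank \(r\), let \(\varphi\) be contraction with \((a_{i})\) plus multiplication by \((b_{i})\). Then \(\varphi^{2}=f\), so \(\varphi\) is a minimal presentation of an MCM module \(M\), and its entries generate \(I\). If \(I\) contains \((u,x)^{3}\), it is thus determined by \(M/\m^{3}M\) as a Fitting ideal. By (TC) there are countably many such \(I\).

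If \(s\geq3\), or if \(s=2\) and \(g\in(x)^{4}\), the cubic part of \(g\) vanishes at uncountably many points of \(\PP^{s-1}\). For each of them, the linear forms in \(x\) which vanish there generate such an ideal together with \((u)+(x)^{2}\). If \(s=2\) and \(g\in(x_{1},x_{2}^{2})^{3}\) in some coordinates, we can use the ideals \((u,x_{1}-\lambda x_{2}^{2},x_{2}^{3})\) for \(\lambda\in k\). So these cases do not occur. The remaining equations are those in the statement \cite[Section 3]{bgs}.
\end{proof}

\begin{lem}\label{lem.form}
Suppose \(\gr_{\m}R\) is a polynomial ring in \(t=(t_{1},\dots,t_{r})\) over \(\varGamma\), \(\varSigma\) or \(\varSigma/(\ell)\). Then \(R\) is isomorphic to, respectively,
\begin{equation*}
\textup{(a)}\ \ \hat{\varGamma}[[t]],\qquad\textup{(b)}\ \ \hat{\varSigma}[[t]],\qquad\textup{(c)}\ \ \hat{\varSigma}[[t]]/(\ell-g)\ \text{ with }\ g\in(t)^{2}k[[t]].
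\end{equation*}
\end{lem}
\begin{proof}
(a) M.\ Schlessinger \cite{sch} proved that \(T^{1}(\varGamma)=0\), and so \(T^{1}(\varGamma[t])=0\). Let \(q_{i}\) be quadrics defining \(\varGamma[t]\). Then \(R\) is defined by power series \(q_{i}+r_{i}\) with all \(r_{i}\) of order at least \(j\), for some \(j\geq3\). Since the \(q_{i}\) generate the initial ideal, the degree \(j\) parts of the \(r_{i}\) define an element of degree \(j-2\) in the normal module of \(\varGamma[t]\). It is induced by a derivation of degree \(j-2\). The corresponding change of coordinates, followed by a change of generators, replaces \(j\) by \(j+1\). The process converges.

(b) and (c) By the Hilbert-Burch theorem \(R\) is defined by the minors of a \(2\times3\) matrix of non-units. The minors of its linear part span the quadrics defining \(\gr_{\m}R\). Minimal resolutions are unique, so after row and column operations the linear part is the standard matrix. In case (b) the six entries are part of a coordinate system and we are done.

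In case (c) we send \(X=(x_{ij})\) to the matrix and obtain \(R=\hat{\varSigma}[[t]]/(\ell-g-g')\), where \(g\in(t)^{2}k[[t]]\) and \(g'\in(X)(X,t)\). For a \(3\times3\) matrix \(b\) one has
\begin{equation*}
\ell(X(1+b))=\ell(X)+\sum_{j}x_{2j}b_{j1}-\sum_{j}x_{1j}b_{j2}.
\end{equation*}
Choose \(b\) with entries in \((X,t)\) such that this equals \(\ell-g'\). The entries of \(X(1+b)\), together with \(t\), are new coordinates, and the ideal of minors is unchanged.
\end{proof}

\begin{lem}\label{lem.four}
If \(d\geq4\), none of the rings in Lemma \ref{lem.form} satisfies \textup{(TC)}.
\end{lem}
\begin{proof}
Two classes \(\xi_{0},\xi_{1}\in\Ext^{1}_{R}(M_{2},M_{1})\) with \(M_{1}\) and \(M_{2}\) MCM define a family over the affine line. Its fibre at \(\lambda\) is the middle term of \(\xi_{0}+\lambda\xi_{1}\). By Lemma \ref{lem.const} it is enough to find such a family with pairwise non-isomorphic fibres. A vector bundle without intermediate cohomology gives a graded MCM module of twisted sections, and for such modules graded \(\Ext^{1}\) is computed on the bundles. By the K{\"u}nneth formula this applies to \(\OO(2,0)\), \(\OO(0,1)\) and \(\OO(-1,0)\) on \(\PP^{1}\times\PP^{2}\).

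(b) The extensions of \(\OO(2,0)\) by \(\OO(0,1)\) form the space \(\cH^{1}(\OO(-2,1))=k^{3}\). There is no non-zero map \(\OO(0,1)\ra\OO(2,0)\), so classes which are not proportional have non-isomorphic middle terms. The corresponding graded \(\varSigma\)-modules are generated in degree zero. They are recovered from the induced \(R\)-modules by reducing modulo \(t\) and passing to the associated graded module.

(a) and (c) Here \(r\geq1\). Put \(\bar{R}=R/(t)\) and let a bar denote reduction to \(\bar{R}\). In case (a) let \(M_{1}=M_{2}\) be induced from the \(\varGamma\)-module \(\bigoplus_{i}\cH^{0}(T_{\PP^{2}}(2i))\). It is MCM since \(\cH^{1}(T_{\PP^{2}}(j))=0\) for \(j\neq-3\). By the Euler sequence \(\cH^{1}(\End T_{\PP^{2}}(2i))\) has dimension three for \(i=-1\) and vanishes otherwise.

In case (c) let \(M_{1}\) and \(M_{2}\) be induced from the \(\varSigma\)-modules of \(\OO(-1,0)\) and \(\OO(2,0)\). For the scroll \(Y'\subset\PP^{1}\times\PP^{2}\) there are exact sequences
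\begin{equation*}
0\ra\OO(i-4,i-1)\lra\OO(i-3,i)\lra\OO_{Y'}(i-3,i)\ra0.
\end{equation*}
They show that \(\cH^{1}(\OO_{Y'}(i-3,i))\) vanishes for \(i<0\) and equals \(\cH^{1}(\OO(-3,0))=k^{2}\) for \(i=0\).

In both cases \(\End(\bar{M}_{i})\) is the completion of a non-negatively graded algebra with \(k\) in degree zero. Let \(P\) be the quotient of \(\Ext^{1}_{\bar{R}}(\bar{M}_{2},\bar{M}_{1})\) by the action of the radicals of these two algebras. The part of lowest degree injects into \(P\). So there are \(\xi_{0},\xi_{1}\in\Ext^{1}_{R}(M_{2},M_{1})\) with independent images in \(P\). Put \(\zeta_{\lambda}=\xi_{0}+\lambda\xi_{1}\) and let \(N_{\lambda}\) be the middle term of \(t_{1}\zeta_{\lambda}\).

The quotient of \(R\) by the regular sequence \(t_{1}^{2},t_{2},\dots,t_{r}\) is \(\bar{R}[\vare]\), and \(M_{i}\) reduces to \(\bar{M}_{i}[\vare]\). Hence \(N_{\lambda}\) reduces to a first order deformation of \(\bar{M}_{1}\oplus\bar{M}_{2}\) whose class is, up to sign, \(\left(\begin{smallmatrix}0&\bar{\zeta}_{\lambda}\\0&0\end{smallmatrix}\right)\). An isomorphism \(N_{\lambda}\cong N_{\lambda'}\) induces an automorphism \((u_{ij})\) of \(\bar{M}_{1}\oplus\bar{M}_{2}\) which intertwines the two classes. This gives \(u_{21}\bar{\zeta}_{\lambda}=0\) and \(u_{11}\bar{\zeta}_{\lambda}=\bar{\zeta}_{\lambda'}u_{22}\). By the first equation \(u_{21}\) is not invertible, so \(u_{11}\) and \(u_{22}\) are. By the second, \(\zeta_{\lambda}\) and \(\zeta_{\lambda'}\) are proportional in \(P\), and \(\lambda=\lambda'\).
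\end{proof}

\begin{thm}\label{thm.list}
Let \(R\) be a complete CM local ring of dimension \(d\geq3\) with residue field \(k\). The following statements are equivalent.
\begin{enumerate}
\item[(i)] \(R\) has countable CM type.
\item[(ii)] \(R\) has bounded CM type.
\item[(iii)] \(R\) satisfies \textup{(TC)}.
\item[(iv)] \(R\) is regular, or a hypersurface of type \(A_{n}\), \(D_{n}\), \(E_{6}\), \(E_{7}\), \(E_{8}\), \(A_{\infty}\) or \(D_{\infty}\), or one of the two rings \eqref{eq.AR}.
\end{enumerate}
If they fail, then for infinitely many \(n\) there are uncountably many indecomposable MCM modules of multiplicity \(n\).
\end{thm}
\begin{proof}
Clearly (i) implies (iii). Proposition \ref{prop.smalo} shows that (ii) implies (iii) and gives the last assertion. Theorem \ref{thm.cone} and Lemmas \ref{lem.hyp}--\ref{lem.four} show that (iii) implies (iv). The hypersurfaces \(A_{\infty}\) and \(D_{\infty}\) have countable and bounded type \cite{bgs,kno,lw:hyp}. The other rings in (iv) have finite type \cite{kno,ar}.
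\end{proof}

\section{Surface singularities}\label{sec.surf}
In this section \(d=2\) and \(U\) is the punctured spectrum of \(R\). It is connected. Taking sections identifies the vector bundles on \(U\) with the MCM modules which are locally free on \(U\). For normal surfaces we follow H.\ Esnault's use of the canonical cover \cite{esn}.

\begin{prop}\label{prop.normal}
If \(R\) is normal and satisfies \textup{(TC)}, then \(R\) has finite CM type.
\end{prop}
\begin{proof}
The singularity is isolated, so \(R\) has countable type. Reflexive modules are MCM, so \(\Cl(R)\) is countable. For a resolution \(W\) with exceptional curve \(Z\), the kernel of \(\Pic W\ra\Cl(R)\) is finitely generated. Hence \(\Pic W\) is countable. It surjects onto each \(\Pic(jZ)\), by Grothendieck's existence theorem and the vanishing of \(\cH^{2}\) on curves. The group \(\Pic^{0}(jZ)\) is smooth of dimension \(\dim\cH^{1}(\OO_{jZ})\). So these spaces vanish and \(R\) is rational.

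Then \(\Cl(R)\) is finite \cite[17.1]{lip}. Let \(R'\) be the cyclic cover defined by the class of \(\omega\). It is normal, Gorenstein and {\'e}tale over \(U\). Every MCM \(R'\)-module \(M'\) is a summand of the reflexive hull of \(R'\ot_{R}M'\). Thus \(R'\) has countable type, and it is rational by the first paragraph. So \(R'\) is regular or a rational double point, and has finite type. Every MCM \(R\)-module \(M\) is a summand of the reflexive hull of \(R'\ot_{R}M\). Hence \(R\) has finite type.
\end{proof}

For non-normal surfaces we use gluing along the conductor, the method by which I.\ Burban and Y.\ Drozd study their MCM modules in \cite{bd}.

\begin{lem}\label{lem.pic}
If \(R\) is reduced and not normal, there is a connected cyclic {\'e}tale cover \(U'\ra U\) with a line bundle of infinite order on \(U'\).
\end{lem}
\begin{proof}
Let \(\tilde{R}\) be the normalisation and \(\tilde{U}\) the preimage of \(U\). Choose a prime \(\p\) of height one where \(R\) is not normal. Let \(A\subsetneq B\) be the artin rings obtained from \(R_{\p}\subset\tilde{R}_{\p}\) by dividing out the conductor. Their residue fields are Laurent series fields over \(k\). By Milnor patching, \(P=B^{\times}/A^{\times}\tilde{R}^{\times}\) is a subquotient of \(\Pic U\). There are three cases.

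Suppose \(B\) is not local. The valuations of two of its residue fields define a surjection \(B^{\times}\ra\mathbb{Z}^{2}\). It kills \(\tilde{R}^{\times}\), and the image of \(A^{\times}\) has rank one. So \(P\) has an element of infinite order and we take \(U'=U\).

Suppose \(B\) is local and the residue field extension has degree \(m\geq2\). Let \(t\in A^{\times}\) lift a uniformiser. By Hensel's lemma \(t\) has an \(m\)th root in \(B\). Use it to patch the \(\mu_{m}\)-torsor \(A[T]/(T^{m}-t)\) with the trivial torsor on \(\tilde{U}\), and patch trivially at the other non-normal points of \(U\). We get an {\'e}tale cover \(U'\ra U\) with a single point over \(\p\), so \(U'\) is connected. Its normalisation has \(m\) points over this point. The first case now applies to the reduced CM local ring \(\cH^{0}(\OO_{U'})\).

Suppose \(B\) is local with the same residue field as \(A\). Then the nilradicals satisfy \(\n_{A}\neq\n_{B}\). Let \(A_{0}\subset A\) be a finite \(R\)-subalgebra which maps onto the valuation ring of the residue field, and put \(B_{0}=A_{0}\tilde{R}\subset B\). This is a finite \(R\)-module, while the non-zero \(R_{\p}\)-module \(\n_{B}/\n_{A}\) is not. Choose \(x\in\n_{B}\) outside \(\n_{A}+B_{0}\). Assume \(\exp(jx)=ua\) with \(j>0\), \(u\in\tilde{R}^{\times}\) and \(a\in A^{\times}\). The residue of \(a\) has valuation zero, so \(a=a_{0}\exp(x')\) with \(a_{0}\in A_{0}\) and \(x'\in\n_{A}\). Then \(\exp(jx-x')\in B_{0}\). Taking the logarithm gives \(jx-x'\in B_{0}\), a contradiction. So \(\exp(x)\) has infinite order in \(P\) and we take \(U'=U\).
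\end{proof}

\begin{prop}\label{prop.nonnormal}
Suppose \(R\) is reduced and not normal. If \(R\) has unbounded CM type, then it has strongly unbounded CM type.
\end{prop}
\begin{proof}
Let \(M\) be an indecomposable MCM module. We find infinitely many indecomposables whose multiplicities lie in a bounded interval, the lower end of which tends to infinity with \(e(M)\).

Suppose \(M\) is not locally free on \(U\). Let \(x_{1},x_{2}\) be parameters and put \(\bx_{j}=(x_{1}^{j},x_{2}^{j})\) and \(Y_{j}=M/\bx_{j}M\). The tensor product of a resolution of \(M\) with the Koszul complex resolves \(Y_{j}\). So \(\mu(\Syz_{2}Y_{j})\) has a bound \(b\) independent of \(j\). For \(j\gg0\), \(Y_{j}\) is indecomposable by (G2). By Lemma \ref{lem.summand} it is a summand of \(M_{j}/\bx_{j}M_{j}\) for an indecomposable summand \(M_{j}\) of \(\Syz_{2}Y_{j}\). We have \(\mu(M)\leq\mu(M_{j})\leq b\), and \(M_{j}\) is locally free on \(U\). No isomorphism class occurs for infinitely many \(j\), since by (G1) it would have \(M\) as a summand.

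Suppose \(M\) is a vector bundle of rank \(r\) on \(U\). Let \(\pi\colon U'\ra U\), of degree \(m\), and the line bundle \(L\) be as in Lemma \ref{lem.pic}. Since \(M\) is a summand of \(\pi_{*}\pi^{*}M\), it is a summand of \(\pi_{*}M'\) for an indecomposable summand \(M'\) of \(\pi^{*}M\). The rank of \(M'\) lies between \(r/m\) and \(r\). The bundles \(M'\ot L^{j}\) have distinct determinants. Each is a summand of \(\pi^{*}\pi_{*}(M'\ot L^{j})\), hence of \(\pi^{*}M_{j}\) for an indecomposable summand \(M_{j}\) of \(\pi_{*}(M'\ot L^{j})\). So the \(M_{j}\) form infinitely many isomorphism classes, with ranks between \(r/m\) and \(mr\).
\end{proof}

\section{The Brauer-Thrall conjecture and the question of Huneke and Leuschke}
We collect the results of the previous sections.

\begin{thm}\label{thm.BT}
Let \(R\) be a complete CM local ring whose residue field is uncountable, algebraically closed and of characteristic zero. If \(R\) has unbounded CM type, then \(R\) has strongly unbounded CM type. Unless \(R\) is a reduced non-normal surface singularity, the infinite families can be chosen uncountable.
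\end{thm}
\begin{proof}
For \(d\leq1\) this is known; see \cite[1.4]{kw}, \cite[17.10]{lw:book} and \cite[Section 2]{lw:bt}. For \(d\geq3\) it is contained in Theorem \ref{thm.list}. Let \(d=2\). If (TC) fails, Proposition \ref{prop.smalo} applies. If (TC) holds, \(R\) is reduced by Lemma \ref{lem.sing} and not normal by Proposition \ref{prop.normal}. Then Proposition \ref{prop.nonnormal} applies.
\end{proof}

\begin{thm}\label{thm.HL}
Let \(R\) be an excellent CM local ring whose residue field is uncountable and of characteristic zero. If \(R\) has an isolated singularity and countable CM type, then \(R\) has finite CM type.
\end{thm}
\begin{proof}
Let \(k_{0}\) be a coefficient field of \(\hat{R}\) with algebraic closure \(k\), and let \(R'\) be the completion of \(\hat{R}\ot_{k_{0}}k\). The flat local map \(R\ra R'\) has closed fibre \(k\). The ring \(\hat{R}\) has an isolated singularity by excellence, and so has \(R'\) by the Jacobian criterion.

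We show that \(R'\) satisfies (TC). Let \(\bx\) be a system of parameters in \(R\) and \(Y=M/\bx M\) for an MCM \(R'\)-module \(M\). Then \(Y\) is defined over a finite separable extension of \(k_{0}\). Hence it is a summand of \(Y_{0}\ot_{R}R'\) for a finite \(R/(\bx)\)-module \(Y_{0}\). By Lemma \ref{lem.summand}, \(Y\) is a summand of \((\Syz^{R}_{d}Y_{0})\ot_{R}R'/(\bx)\). Since \(R\) has countably many MCM modules, there are countably many possibilities for \(Y\).

It follows that \(R'\) has countable type. For \(d\leq1\) this implies finite type by \cite[1.4]{kw} and \cite[Section 2]{lw:bt}. For \(d=2\) we use Proposition \ref{prop.normal}. For \(d\geq3\) we use Theorem \ref{thm.list}, as \(A_{\infty}\) and \(D_{\infty}\) are not isolated singularities. Finally, finite CM type descends along flat local maps with CM closed fibre \cite[1.6]{wie}.
\end{proof}

\end{document}
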